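\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inv}{^{-1}}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Wiener's Theorem without Amenability]{Wiener's Tauberian Theorem without Amenability and the Closed Ideals of Arithmetic Group Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group which satisfies Wiener's Tauberian theorem need not be amenable. More precisely, we determine all closed two-sided ideals of $\ell^1(\SL_n(R))$, where $n\geq 3$ and $R$ is a ring of $S$-integers with infinitely many units. Each of them is the kernel of a unitary representation, and after division by the center each non-zero one has finite codimension. The same method shows that every group is contained in a group whose $\ell^1$-algebra has only three closed ideals.
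\end{abstract}

\maketitle

\section{Introduction}

The translates of a function $f\in L^1(\bR)$ span a dense subspace precisely when the Fourier transform of $f$ has no zeros~\cite{wiener}. On a general locally compact group $G$ one uses translations from both sides, and the irreducible unitary representations take over the role of the exponentials. Thus $G$ is called a \emph{Wiener group} if every proper closed two-sided ideal of $L^1(G)$ is annihilated by an irreducible unitary representation~\cite{leptin,palmer}. The difficulty with this property is that a closed ideal provides only a representation on a Banach space, and from this one has to produce a representation on a Hilbert space.

Semidirect products of abelian groups~\cite{leptin}, nilpotent groups~\cite{ludwig}, and compactly generated groups of polynomial growth~\cite{losert} are Wiener groups. All of them are amenable. Amenability is not sufficient, because there is a solvable Lie group without the Wiener property~\cite{LP}. The known results do suggest that it is necessary. Wiener's theorem fails for $\SL_2(\bR)$~\cite{EM} and, by a theorem of Duflo (see~\cite{leptin}), for non-compact connected semisimple Lie groups. Recently Carter and White~\cite{CW} showed that it fails for the non-abelian split reductive groups over non-archimedean local fields and for other non-amenable groups with a Gelfand pair. One is therefore led to ask:
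\begin{center}
\emph{Is every Wiener group amenable?}
\end{center}
To our knowledge this question has been open, even for discrete groups.

The corresponding question about the symmetry of $L^1(G)$ dates from the 1960s and was answered affirmatively by Samei and Wiersma~\cite{SW}. Omland~\cite{omland} has since characterized the discrete groups with symmetric group algebra. The finitely generated ones are the virtually nilpotent groups. Since symmetry is the usual tool for turning a simple module into a unitary representation, the standard proof of Wiener's theorem cannot work for any non-amenable group.

We will show that the answer is nevertheless negative. The following concrete case illustrates our results.

\begin{Th}\label{Th:intro}
Let $\Gamma=\SL_3(\bZ[1/2])$. Every non-zero closed two-sided ideal of $\ell^1(\Gamma)$ is the preimage of an ideal in the group algebra of a finite quotient of $\Gamma$.

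Consequently $\Gamma$ is a Wiener group. The two-sided translates of $f\in\ell^1(\Gamma)$ span a dense subspace of $\ell^1(\Gamma)$ if and only if
\[
\sum_{x\in\Gamma}f(x)\pi(x)\neq 0
\]
for every irreducible representation $\pi$ of a finite quotient of $\Gamma$.
\end{Th}

This group contains non-abelian free groups. It is a lattice in $\SL_3(\bR)\times\SL_3(\bQ_2)$, so it is finitely generated and has Kazhdan's property~(T)~\cite{margulis}. Neither of the two ambient factors is a Wiener group.

Theorem~\ref{Th:intro} can also be read as an extension of the normal subgroup theorem~\cite{BMS,margulis} from quotients of $\Gamma$ to quotients of $\ell^1(\Gamma)$. The closest earlier results of this kind concern Hilbert space. They are the classification of traces by Bekka~\cite{bekka} and by Peterson and Thom~\cite{PT}, and the theorems on weak containment of the regular representation in~\cite{BH,BBHP}. These rely on positivity and therefore apply only to ideals that are already known to come from unitary representations. On the algebraic side, Bonvallet, Hartley, Passman, and Smith~\cite{BHPS} found groups whose group ring has only three ideals. This does not decide the Wiener property either, because a closed ideal of an $\ell^1$-algebra need not contain any non-zero finitely supported function.

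Our substitute for positivity comes from time-frequency analysis. In their work on localization operators, D\"orfler and Gr\"ochenig~\cite{DG} proved a finite intersection property for weak$^*$-closed, lattice-invariant subspaces of the modulation space $M^\infty$. Their idea is to translate each function so that it nearly attains its supremum in a fixed compact set, which prevents weak$^*$-limits from vanishing. We apply this idea to the annihilator of an ideal, translating from the left and solving eigenvalue equations on the right. This yields exact joint eigenfunctions, first for an abelian group of unipotent matrices and then for the whole triangular subgroup. The Bruhat decomposition forces a suitable eigenfunction to vanish outside the triangular subgroup, and its conjugates converge to a point mass.

The method has some further consequences.
\begin{itemize}
\item Spectral synthesis holds for our groups: every closed ideal is an intersection of kernels of irreducible unitary representations. By Malliavin's theorem~\cite{malliavin} this is false for every infinite discrete abelian group.
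\item If $K$ is a field of characteristic zero and $n\geq 2$, then $\ell^1(\mathrm{PSL}_n(K))$ has exactly three closed ideals. Moreover, $\SL_2(\bR)$ with the discrete topology is a Wiener group.
\item Every group is a subgroup of a discrete Wiener group.
\item A uniformly bounded representation of $\SL_3(\bZ[1/2])$ on a Banach space either has finite image or is injective on the whole $\ell^1$-algebra.
\end{itemize}

Section~\ref{Se:Var} treats invariant subspaces of $\ell^\infty(\Gamma)$ for an arbitrary discrete group and contains the construction of eigenfunctions. In Section~\ref{Se:Main} we prove a dichotomy for the invariant subspaces on special linear groups (Theorem~\ref{Th:Main}) and extend it to some other groups. The Wiener property is deduced in Section~\ref{Se:Con}. An elementary lemma on invariant sets of characters is proved in the appendix.

\section{Invariant Subspaces and Their Eigenfunctions}\label{Se:Var}

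\subsection{Ideals and Varieties}\label{Se:Id}
Let $\Gamma$ be a discrete group with identity $e$. Ideals are always two-sided, and a character is a homomorphism into the unit circle $\bT$. We pair $\ell^1(\Gamma)$ and $\ell^\infty(\Gamma)$ by $\langle f,\vf\rangle=\sum_x f(x)\vf(x)$. On bounded subsets of $\ell^\infty(\Gamma)$ the weak$^*$-topology is the topology of pointwise convergence. Right translations are denoted by
\[
\rho(a)\vf(x)=\vf(xa),\qquad \rho(f)=\sum_{a\in\Gamma}f(a)\rho(a)\quad\text{for } f\in\ell^1(\Gamma).
\]
Then $\rho(f*g)=\rho(f)\rho(g)$ and $\|\rho(f)\|\leq\|f\|_1$, and $\rho(f)$ commutes with left translations.

A \emph{variety} is a weak$^*$-closed subspace $\cW\subseteq\ell^\infty(\Gamma)$ that is invariant under left and right translations. By the Hahn--Banach theorem, $J\mapsto J^\perp$ is a bijection from the closed ideals of $\ell^1(\Gamma)$ onto the varieties. The set
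\[
N(\cW)=\{a\in\Gamma:\rho(a)\vf=\vf\text{ for all }\vf\in\cW\}
\]
is the kernel of a representation and hence a normal subgroup of $\Gamma$.

We call $\vf$ \emph{normalized} if $\vf(e)=\|\vf\|_\infty=1$. The normalized elements of a variety form a convex, weak$^*$-compact set that is invariant under conjugation.

\subsection{A Finite Intersection Property}
Part~(ii) of the next lemma is the finite intersection property of~\cite{DG}, transferred to $\ell^\infty(\Gamma)$. We also need a version for approximate solutions.

\begin{Lem}\label{Le:FIP}
(i) Let $\cW\subseteq\ell^\infty(\Gamma)$ be a weak$^*$-closed, left-invariant subspace and let $\cF\subseteq\ell^1(\Gamma)$. Assume that for every finite set $\cF_0\subseteq\cF$ and every $\eps>0$ there is $\vf\in\cW$ with
\[
\|\vf\|_\infty=1\quad\text{and}\quad\|\rho(f)\vf\|_\infty\leq\eps\quad\text{for } f\in\cF_0 .
\]
Then there is a normalized $\vf\in\cW$ with $\rho(f)\vf=0$ for all $f\in\cF$.

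(ii) A decreasing sequence of non-zero, weak$^*$-closed, left-invariant subspaces of $\ell^\infty(\Gamma)$ has a non-zero intersection.
\end{Lem}

\begin{proof}
(i) Let $C(\cF_0,\eps)$ be the set of all $\vf\in\cW$ such that $\|\vf\|_\infty\leq 1$, $\operatorname{Re}\vf(e)\geq 1-\eps$, and $\|\rho(f)\vf\|_\infty\leq\eps$ for $f\in\cF_0$. This set is weak$^*$-compact. To see that it is non-empty, take $\vf$ as in the hypothesis and $x_0$ with $|\vf(x_0)|\geq1-\eps$. A unimodular multiple of $x\mapsto\vf(x_0x)$ then lies in $C(\cF_0,\eps)$. The intersection of finitely many of these sets contains another one. So they have a common element, which has the required properties.

(ii) By (i) with $\cF=\emptyset$, each subspace contains a normalized function. The sets of their normalized elements are compact and decreasing, so they have a common element.
\end{proof}

Let $H$ be a subgroup of $\Gamma$. We say that a character $\chi$ of $H$ \emph{occurs} in the variety $\cW$ if there is a non-zero $\vf\in\cW$ with
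\begin{equation}\label{eq:eigen}
\rho(h)\vf=\chi(h)\vf\qquad\text{for all }h\in H .
\end{equation}
By Lemma~\ref{Le:FIP}(i) with $\cF=\{\delta_h-\chi(h)\delta_e:h\in H\}$, it suffices to solve \eqref{eq:eigen} approximately on finite subsets of $H$, and the solution can be chosen to be normalized.

\subsection{Characters of Abelian Subgroups}
For abelian subgroups we recover some standard facts of spectral theory.

\begin{Lem}\label{Le:Ab}
Let $\cW$ be a variety, $A$ a countable abelian subgroup of $\Gamma$, and $X\subseteq\widehat A$ the set of characters that occur in $\cW$.

(i) $X$ is closed and invariant under the normalizer of $A$.

(ii) If $a\in A$ and $\chi(a)=1$ for all $\chi\in X$, then $a\in N(\cW)$.
\end{Lem}

\begin{proof}
(i) If $\chi$ lies in the closure of $X$, then the eigenfunctions of nearby characters solve \eqref{eq:eigen} approximately on any given finite set. Hence $\chi\in X$. If $g$ normalizes $A$ and $\vf$ is an eigenfunction for $\chi$, then $\rho(g)\vf$ is an eigenfunction for $a\mapsto\chi(g\inv ag)$.

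(ii) Assume that $a\notin N(\cW)$, and list the elements of $A$ as $a_1=a,a_2,\dots$. We construct non-zero, weak$^*$-closed subspaces $\cW=\cW_0\supseteq\cW_1\supseteq\cdots$ that are invariant under $\rho(A)$ and under left translations.

The operator $\rho(a_k)$ is an invertible isometry of $\cW_{k-1}$. Its spectrum is a non-empty subset of $\bT$ and thus consists of approximate eigenvalues. Choose $\lambda_k$ in this spectrum. We may take $\lambda_1\neq1$, because an invertible isometry with spectrum $\{1\}$ is the identity by Gelfand's theorem~\cite{gelfand}. By Lemma~\ref{Le:FIP}(i) the space
\[
\cW_k=\{\vf\in\cW_{k-1}:\rho(a_k)\vf=\lambda_k\vf\}
\]
is non-zero, and it has the required invariance. Lemma~\ref{Le:FIP}(ii) now provides a joint eigenfunction of $\rho(A)$. Its character $\chi\in X$ satisfies $\chi(a)=\lambda_1\neq1$.
\end{proof}

\subsection{Characters of Amenable Subgroups}
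We use three classical properties of an amenable group $H$, see~\cite{paterson}.
\begin{itemize}
\item[(a)] (Day) Every action of $H$ by continuous affine maps on a non-empty compact convex subset of a locally convex space has a fixed point.
\item[(b)] (Reiter) For every finite $F\subseteq H$ and $\eps>0$ there is a finitely supported probability measure $\mu$ on $H$ with $\|\delta_h*\mu-\mu\|_1\leq\eps$ for $h\in F$. After convolving $\mu$ from the right with its reflection, we may assume that $\mu$ is symmetric.
\item[(c)] (Kesten~\cite{kesten}) Every finitely supported symmetric probability measure $\mu$ on $H$ satisfies $\limsup_k\mu^{*k}(e)^{1/k}=1$.
\end{itemize}

The first of them produces eigenfunctions with prescribed zeros. Condition \eqref{eq:shoda} below is the one in the irreducibility criterion of Shoda and Mackey for monomial representations.

\begin{Lem}\label{Le:Zero}
Let $H$ be an amenable subgroup of $\Gamma$ and $\chi$ a character of $H$ that occurs in the variety $\cW$. Then there is a normalized $\vf\in\cW$ with $\vf|_H=\chi$ that vanishes at every $x\in\Gamma$ for which
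\begin{equation}\label{eq:shoda}
\chi(h)\neq\chi(x\inv hx)\quad\text{for some }h\in H\cap xHx\inv .
\end{equation}
\end{Lem}

\begin{proof}
The normalized solutions of \eqref{eq:eigen} in $\cW$ form a non-empty compact convex set. For such a solution we have $\vf(h\inv xh)=\chi(h)\vf(h\inv x)$, so its conjugate by $h\in H$ is again a normalized solution. By~(a) some $\vf$ in this set is fixed under conjugation by $H$. It satisfies $\vf(hx)=\vf(xh)=\chi(h)\vf(x)$ for all $h\in H$ and $x\in\Gamma$. If $h\in H\cap xHx\inv$, then
\[
\chi(h)\vf(x)=\vf(hx)=\vf\big(x(x\inv hx)\big)=\chi(x\inv hx)\vf(x).
\]
Thus \eqref{eq:shoda} implies $\vf(x)=0$.
\end{proof}

In the other direction, a function with many zeros produces eigenfunctions.

\begin{Lem}\label{Le:Kes}
Let $H$ be an amenable subgroup of $\Gamma$ and $\chi$ a character of $H$. If the variety $\cW$ contains a normalized function $\Phi$ with $\overline{\chi}\,\Phi\geq0$ on $H$, then $\chi$ occurs in $\cW$.
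\end{Lem}

\begin{proof}
Given a finite set $F\subseteq H$ and $\eps>0$, choose a symmetric $\mu$ as in~(b) and set $\nu=\overline{\chi}\mu$. Then $\nu^{*k}=\overline{\chi}\mu^{*k}$, and therefore
\[
\rho(\nu)^k\Phi(e)=\sum_{h\in H}\mu^{*k}(h)\overline{\chi(h)}\Phi(h)\geq\mu^{*k}(e).
\]
By~(c), the contraction $\rho(\nu)$ has spectral radius $1$ on $\cW$. It therefore has an approximate eigenvalue $\lambda\in\bT$, and we can choose $\vf\in\cW$ with $\|\vf\|_\infty=1$ and $\|\rho(\nu)\vf-\lambda\vf\|_\infty\leq\eps$.

For $h\in F$ we have $\|\delta_h*\nu-\chi(h)\nu\|_1=\|\delta_h*\mu-\mu\|_1\leq\eps$. Hence
\[
\|(\rho(h)-\chi(h))\vf\|_\infty\leq\|(\rho(h)-\chi(h))\rho(\nu)\vf\|_\infty+2\eps\leq3\eps ,
\]
and Lemma~\ref{Le:FIP}(i) applies.
\end{proof}

\section{From Solvable Subgroups to the Whole Group}\label{Se:Main}

Unless stated otherwise, $R$ is a countable integral domain such that
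\begin{equation}\label{eq:ring}
R\text{ has a unit }\eta\text{ of infinite order, and }R/dR\text{ is finite for all }d\neq0 .
\end{equation}
Examples are the countable fields of characteristic zero and the rings of $S$-integers in global fields that have infinitely many units, such as $\bZ[1/p]$, $\bZ[\sqrt2]$, and $\mathbb{F}_q[t,t\inv]$.

Let $\Gamma=\SL_n(R)$ with $n\geq2$, and let $Z$ be the finite group of scalar matrices in $\Gamma$. For $\omega\in\widehat Z$ we set
\[
\ell^\infty_\omega=\{\vf\in\ell^\infty(\Gamma):\vf(zx)=\omega(z)\vf(x)\text{ for }z\in Z,\ x\in\Gamma\}.
\]
Averaging over $Z$ shows that every variety $\cW$ is the direct sum of the varieties $\cW\cap\ell^\infty_\omega$. It is therefore enough to study these summands.

\begin{Th}\label{Th:Main}
Let $R$ be a countable integral domain satisfying \eqref{eq:ring}, let $\Gamma=\SL_n(R)$ with $n\geq3$, and let $\cW\subseteq\ell^\infty_\omega$ be a variety. Then $\cW=\ell^\infty_\omega$, or $N(\cW)$ contains an elementary matrix different from the identity.
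\end{Th}

The proof uses three subgroups $A\subseteq B\subseteq P$. Here $B$ is the solvable group of upper triangular matrices in $\Gamma$, and
\[
A=\left\{a(v)=\begin{pmatrix}I_{n-1}&v\\0&1\end{pmatrix}:v\in R^{n-1}\right\},\qquad
P=\left\{\begin{pmatrix}g&w\\0&d\end{pmatrix}\in\Gamma\right\},
\]
where $g$ has size $n-1$. An element $p\in P$ with diagonal blocks $g$ and $d$ acts on $A$ by
\begin{equation}\label{eq:conj}
p\,a(v)\,p\inv=a(d\inv gv).
\end{equation}
In particular, the centralizer of $A$ in $P$ is $ZA$.

\subsection{Eigenfunctions of the Triangular Subgroup}\label{Se:Tri}
The results of this subsection hold for all $n\geq2$. We first pass from $A$ to $B$. Restriction to a subgroup such as $A$ is also the first step in the classification of traces in~\cite{bekka}.

\begin{Lem}\label{Le:AtoB}
If every character of $A$ occurs in the variety $\cW\subseteq\ell^\infty_\omega$, then $\cW$ contains a normalized function that vanishes on $B\setminus Z$.
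\end{Lem}

\begin{proof}
For $p\in P\setminus ZA$ let $A_p=\{p\inv apa\inv:a\in A\}$. By \eqref{eq:conj} this subgroup is the image of a non-zero $R$-linear endomorphism of $R^{n-1}$, so it is infinite. Its annihilator has infinite index in $\widehat A$ and hence Haar measure zero. Since $P$ is countable, almost every $\chi\in\widehat A$ is non-trivial on all the groups $A_p$. We call such characters generic.

For generic $\chi$, Lemma~\ref{Le:Zero} gives a normalized $\vf_\chi\in\cW$ that vanishes on $P\setminus ZA$ and satisfies $\vf_\chi(za)=\omega(z)\chi(a)$ for $z\in Z$, $a\in A$. By the strong law of large numbers there are generic characters $\chi_1,\chi_2,\dots$ such that $k\inv\sum_{j\leq k}\chi_j(a)\to0$ for every $a\in A\setminus\{e\}$. Any weak$^*$-cluster point of the averages $k\inv\sum_{j\leq k}\vf_{\chi_j}$ is normalized and vanishes on $P\setminus Z$.
\end{proof}

The main step is the passage from $B$ to $\Gamma$.

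\begin{Pro}\label{Pro:BtoG}
If the variety $\cW\subseteq\ell^\infty_\omega$ contains a normalized function that vanishes on $B\setminus Z$, then $\cW=\ell^\infty_\omega$.
\end{Pro}

The hypothesis gives no information about the values of the function outside $B$. We will replace it by an eigenfunction for the following character. This is the point at which \eqref{eq:ring} is needed.

\begin{Lem}\label{Le:Reg}
There is a character $\chi$ of $B$ with $\chi|_Z=\omega$ such that \eqref{eq:shoda} holds, with $H=B$, for every $x\in\Gamma\setminus B$.
\end{Lem}

\begin{proof}
The $n$-th roots of unity $\zeta\in R$ and the unit $\eta$ generate a direct product in $R^\times$. So there are characters $\theta_1,\dots,\theta_n$ of $R^\times$ with
\[
\theta_j(\eta)=\exp(ij),\qquad\theta_1(\zeta)=\omega(\zeta I),\qquad\theta_j(\zeta)=1\quad\text{for }j\geq2 .
\]
The character $\chi(b)=\prod_j\theta_j(b_{jj})$ of $B$ extends $\omega$.

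Let $x\in\Gamma\setminus B$. By the Bruhat decomposition over the field of fractions of $R$, we have $x=b_1wb_2$ with invertible upper triangular matrices $b_1,b_2$ and a permutation matrix $w$. Write $we_j=e_{\sigma(j)}$. Since $x\notin B$, the permutation $\sigma$ is not the identity.

Choose $d\in R\setminus\{0\}$ such that $db_1$ and $db_1\inv$ have entries in $R$. By \eqref{eq:ring} there is $k\geq1$ with $\eta^k\equiv1$ modulo $d^2R$. Set
\[
c_j=2j-n-1,\qquad t=\operatorname{diag}(\eta^{kc_1},\dots,\eta^{kc_n}),\qquad h=b_1tb_1\inv .
\]
Then $\det h=1$, and $h=I+b_1(t-I)b_1\inv$ has entries in $R$. Thus $h\in B$, and $h$ has the same diagonal as $t$. The matrix $x\inv hx=b_2\inv(w\inv tw)b_2$ lies in $\Gamma$ and is upper triangular with $j$-th diagonal entry $\eta^{kc_{\sigma(j)}}$. Hence $x\inv hx\in B$ and
\[
\chi(h)\,\overline{\chi(x\inv hx)}=\exp\Big(ik\sum_{j=1}^n j\,(c_j-c_{\sigma(j)})\Big)=\exp\Big(ik\sum_{j=1}^n(j-\sigma(j))^2\Big).
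\]
The last sum is a positive integer, so this number is different from $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pro:BtoG}]
Let $\Phi$ be the given function and $\chi$ the character of Lemma~\ref{Le:Reg}. Since $\Phi|_Z=\omega$, we have $\overline\chi\,\Phi=\one_Z$ on $B$. By Lemma~\ref{Le:Kes}, $\chi$ occurs in $\cW$. By Lemma~\ref{Le:Zero}, $\cW$ then contains the function $\vf$ that equals $\chi$ on $B$ and vanishes outside $B$.

Let $F\subseteq\Gamma\setminus Z$ be finite. Over the field of fractions, the eigenvectors of the matrices in $F$ lie in finitely many hyperplanes. Each hyperplane contains at most $n-1$ of the vectors $(1,r,\dots,r^{n-1})^T$, $r\in R$. Since $R$ is infinite, one of these vectors, say $v$, is not an eigenvector of any $x\in F$. Let $\gamma\in\Gamma$ be a lower triangular unipotent matrix with first column $v$. Then $\gamma\inv x\gamma\notin B$ for $x\in F$.

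The normalized function $x\mapsto\vf(\gamma\inv x\gamma)$ therefore belongs to $\cW$, vanishes on $F$, and equals $\omega$ on $Z$. Letting $F$ increase, we obtain $\omega\one_Z\in\cW$. The translates of $\omega\one_Z$ span the finitely supported functions in $\ell^\infty_\omega$, and these are weak$^*$-dense in $\ell^\infty_\omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:Main}}
Let $X\subseteq\widehat A$ be the set of characters that occur in $\cW$. By Lemma~\ref{Le:Ab}(i) and \eqref{eq:conj}, $X$ is closed and invariant under the natural action of $\SL_{n-1}(R)$. Since $n-1\geq2$, Lemma~\ref{Le:App} in the appendix leaves two possibilities.

If $X=\widehat A$, then $\cW=\ell^\infty_\omega$ by Lemma~\ref{Le:AtoB} and Proposition~\ref{Pro:BtoG}. Otherwise there is $r\neq0$ such that $\chi(a(re_1))=1$ for all $\chi\in X$. Then the elementary matrix $a(re_1)$ belongs to $N(\cW)$ by Lemma~\ref{Le:Ab}(ii). \qed

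\subsection{Variations of Theorem~\ref{Th:Main}}
For $n=2$ only the diagonal matrices act on $A\cong R$. This is still enough if the unit group is large.

\begin{Th}\label{Th:Var}
The conclusion of Theorem~\ref{Th:Main} also holds for

(i) $\Gamma=\SL_2(\bZ[1/m])$, where $m$ has two distinct prime factors, and

(ii) $\Gamma=\SL_n(K)$, where $n\geq2$ and $K$ is any field of characteristic zero.
\end{Th}

\begin{proof}
Whenever $n=2$ and $R$ is countable, we identify $A$ with $R$ and define $X$ as above. It is invariant under $\chi\mapsto\chi(t^2\,\cdot)$ for all $t\in R^\times$.

(i) Let $p\neq q$ be primes dividing $m$. The closed set $X_0=\{\chi(1):\chi\in X\}\subseteq\bT$ is invariant under taking $p^2$-th and $q^2$-th powers. By Furstenberg's theorem~\cite{furstenberg}, such a set is finite or equal to $\bT$.

If $X_0$ is finite, it consists of roots of unity, and $a(r)\in N(\cW)$ for some integer $r\geq1$ by Lemma~\ref{Le:Ab}(ii). If $X_0=\bT$, then by invariance every character of $m^{-2k}\bZ$ is the restriction of an element of $X$. These subgroups exhaust $R$, so $X=\widehat A$. Now apply Lemma~\ref{Le:AtoB} and Proposition~\ref{Pro:BtoG}.

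(ii) First let $K$ be countable, so that only $n=2$ is new. If $a(1)\notin N(\cW)$, then $X$ contains a character $\psi\neq1$. For $t\neq0$ let $\vf_t\in\cW$ be the function that Lemma~\ref{Le:Zero} assigns to $\psi(t^2\,\cdot)$. It vanishes on $B\setminus ZA$, because $(s^2-1)K=K$ whenever $s^2\neq1$. Set $\vf_0=\vf_1$, choose an invariant mean $\mathfrak m$ on the additive group of $K$, and let $\Phi(x)$ be the mean of $t\mapsto\vf_t(x)$. Then $\Phi$ lies in the weak$^*$-closed convex hull of the $\vf_t$. So it is a normalized element of $\cW$ that vanishes on $B\setminus ZA$.

For $v\neq0$ we have $\Phi(a(v))=\mathfrak m(g)$ with $g(t)=\psi(t^2v)$. If $h\neq h'$, then $g(t+h)\overline{g(t+h')}$ is a constant multiple of the non-trivial character $t\mapsto\psi(2(h-h')vt)$ and has mean zero. Consequently
\[
|\mathfrak m(g)|^2\leq\mathfrak m\Big(\Big|\frac1k\sum_{h=1}^k g(\cdot+h)\Big|^2\Big)=\frac1k
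\]
for every $k$. Thus $\Phi$ vanishes on $B\setminus Z$, and $\cW=\ell^\infty_\omega$ by Proposition~\ref{Pro:BtoG}.

Now let $K$ be arbitrary and $\cW\neq\ell^\infty_\omega$. Choose $f\in\ell^1(\Gamma)$ that annihilates $\cW$ but not $\ell^\infty_\omega$. There is a countable subfield $K_0$ such that $\Gamma_0=\SL_n(K_0)$ contains $Z$ and the support of $f$. The weak$^*$-closure of $\cW|_{\Gamma_0}$ is a variety on $\Gamma_0$. It is annihilated by $f$ and is therefore a proper subspace of $\ell^\infty_\omega(\Gamma_0)$. By the countable case there is an elementary matrix $u\neq e$ with $\vf(u)=\vf(e)$ for all $\vf\in\cW$. Since $\cW$ is left-invariant, $u\in N(\cW)$.
\end{proof}

The lemmas of Section~\ref{Se:Var} are not restricted to matrix groups. A group is \emph{existentially closed} if every finite system of equations and inequations over it that is solvable in a larger group is solvable in the group itself. Such groups are simple. Every group embeds in one of them, and every countable group embeds in a countable one~\cite{HS}. The next result is the $\ell^1$-version of a theorem in~\cite{BHPS}.

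\begin{Th}\label{Th:EC}
If $\Gamma$ is existentially closed, then the only closed ideals of $\ell^1(\Gamma)$ are $\{0\}$, the ideal $\{f:\sum_xf(x)=0\}$, and $\ell^1(\Gamma)$. In particular, every group is a subgroup of a discrete Wiener group.
\end{Th}

\begin{proof}
Let $\cW$ be a variety that contains a non-constant function. We have to show that $\delta_e\in\cW$. Since $\Gamma$ is simple, $N(\cW)=\{e\}$.

Let $x_0=e,x_1,\dots,x_k$ be distinct elements of $\Gamma$. The wreath product $(\bZ/2\bZ)\wr\Gamma$ contains an involution $a$ whose conjugates $a_j=x_j\inv ax_j$ form a basis of an elementary abelian group $D$ of order $2^{k+1}$. This property is expressed by finitely many equations and inequations, so we can find such an $a$ in $\Gamma$. Every automorphism of $D$ is a conjugation in an HNN extension of $\Gamma$, and hence in $\Gamma$ itself. Thus the normalizer of $D$ acts transitively on $\widehat D\setminus\{1\}$.

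By Lemma~\ref{Le:Ab}, every non-trivial character of $D$ occurs in $\cW$. We take the one with $\chi(a_0)=-1$ and $\chi(a_j)=1$ for $j\geq1$. Lemma~\ref{Le:Zero} gives a normalized function in $\cW$ that vanishes at $x_1,\dots,x_k$. These functions converge pointwise to $\delta_e$ as the finite set increases.

Finally, both proper ideals are annihilated by the trivial representation, so $\Gamma$ is a Wiener group.
\end{proof}

\subsection{The Wiener Property and Spectral Synthesis}\label{Se:Con}
We now consider the following discrete groups $\Gamma$:
\begin{itemize}
\item[(I)] $\SL_n(R)$, where $n\geq3$ and $R$ is the ring of $S$-integers of a global field, with $S$ finite and $R^\times$ infinite;
\item[(II)] $\SL_2(\bZ[1/m])$, where $m$ has two distinct prime factors;
\item[(III)] $\SL_n(K)$, where $n\geq2$ and $K$ is a field of characteristic zero.
\end{itemize}
In each of them, \emph{a normal subgroup that is not contained in $Z$ has finite index}. For (I) and (II) this is the normal subgroup theorem, see~\cite{BMS} and~\cite[Ch.~VIII]{margulis}. In case (III) it is classical that such a subgroup equals $\Gamma$.

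\begin{Th}\label{Th:Wiener}
Let $\Gamma$ be one of the groups (I)--(III), and let $\overline\Gamma=\Gamma/Z$.

(i) Every proper closed ideal of $\ell^1(\Gamma)$ is the intersection of a non-empty family of kernels of irreducible unitary representations. In particular, $\Gamma$ is a Wiener group.

(ii) Every non-zero closed ideal of $\ell^1(\overline\Gamma)$ is the preimage of an ideal in the group algebra of a finite quotient of $\overline\Gamma$. In case (III), $\ell^1(\overline\Gamma)$ has exactly three closed ideals.
\end{Th}

\begin{proof}
Let $J$ be a closed ideal of $\ell^1(\Gamma)$ and $\cW_\omega=J^\perp\cap\ell^\infty_\omega$. By Theorems~\ref{Th:Main} and~\ref{Th:Var}, either $\cW_\omega=\ell^\infty_\omega$, or the normal subgroup $N(\cW_\omega)$ is not contained in $Z$ and hence has finite index.

(i) In the first case the variety $\cW_\omega$ is generated by the positive definite function $\omega\one_Z$. In the second case it is a two-sided invariant space of functions on a finite group. It is then generated by the traces of some irreducible representations of that group, and these are positive definite as well.

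If $\vf=\langle\pi(\cdot)\xi,\xi\rangle$ for a unitary representation $\pi$ with cyclic vector $\xi$, then $f\in\ell^1(\Gamma)$ annihilates all two-sided translates of $\vf$ exactly when $\pi(f)=0$. Taking a direct sum, we find that $J$ is the kernel of a unitary representation $\pi$, which is non-zero when $J$ is proper. The irreducible representations of the $C^*$-algebra generated by $\pi(\Gamma)$ separate its points, and their kernels in $\ell^1(\Gamma)$ intersect in $J$.

(ii) We identify $\ell^\infty(\overline\Gamma)$ with $\ell^\infty_\omega$ for $\omega=1$. The annihilator of a non-zero closed ideal is a proper subspace of it, so it consists of functions on a finite quotient $Q$ of $\overline\Gamma$. The ideal therefore contains the kernel of the canonical map $\ell^1(\overline\Gamma)\to\bC[Q]$. In case (III) the group $Q$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:intro}]
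The group $\SL_3(\bZ[1/2])$ is of type (I) and has $Z=\{e\}$, so Theorem~\ref{Th:Wiener} gives the description of the ideals and the Wiener property. The closed span of the two-sided translates of $f$ is the closed ideal generated by $f$. If it is proper and $f\neq0$, then it is the preimage of a proper ideal of some $\bC[Q]$, and an irreducible representation of $Q$ annihilates it. If $f=0$, the trivial representation does. Conversely, if $\pi(f)=0$, then all translates of $f$ lie in the proper closed ideal $\ker\pi$.
\end{proof}

\begin{Cor}
Let $\overline\Gamma$ be as in Theorem~\ref{Th:Wiener}, and let $\pi$ be a uniformly bounded representation of $\overline\Gamma$ on a Banach space. If $\pi(\overline\Gamma)$ is infinite, then $\pi(f)\neq0$ for every non-zero $f\in\ell^1(\overline\Gamma)$.
\end{Cor}

\begin{proof}
The kernel of $\pi$ in $\ell^1(\overline\Gamma)$ is a closed ideal. If it is non-zero, then it contains $\delta_x-\delta_e$ for all $x$ in a subgroup of finite index, and $\pi(\overline\Gamma)$ is finite.
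\end{proof}

\begin{rem}
Our argument does not cover $\SL_n(\bZ)$. In that group $B\cap xBx\inv$ is finite for $x$ in the open Bruhat cell, and the construction of Lemma~\ref{Le:Reg} is not available. We do not know whether Theorem~\ref{Th:Wiener} holds for $\SL_n(\bZ)$ with $n\geq3$.
\end{rem}

\appendix
\section{Invariant Sets of Characters}

For $R=\bZ$ the following lemma is the well-known fact that a proper closed $\SL_m(\bZ)$-invariant subset of the $m$-torus is a finite set of torsion points. We include a proof that works for all our rings.

\begin{Lem}\label{Le:App}
Let $R$ be a countably infinite integral domain, let $m\geq2$, and let $X$ be a closed $\SL_m(R)$-invariant set of characters of $R^m$. Then $X$ contains all characters, or there is $r\in R\setminus\{0\}$ such that $\chi(re_1)=1$ for all $\chi\in X$.
\end{Lem}

\begin{proof}
Let $M$ be the compact dual of the additive group of $R$, written additively. It is an $R$-module under $(ry)(s)=y(rs)$. We regard $X$ as a subset of $M^m$. Invariance under elementary matrices means that $X$ is stable under the moves $y_j\mapsto y_j+ry_l$ for $j\neq l$ and $r\in R$.

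For $y\in M$ the annihilator of the subgroup $Ry$ is $\{s\in R:sy=0\}$. Call $y$ \emph{free} if this annihilator is zero, that is, if $Ry$ is dense in $M$. For $s\neq0$ the set $\{y:sy=0\}$ annihilates the infinite group $sR$ and thus has measure zero. Hence almost every $y$ is free, and the free elements are dense.

Assume that the second alternative fails, and list the non-zero elements of $R$ as $r_1,r_2,\dots$. For each $k$ there is $y^{(k)}\in X$ with $r_1\cdots r_k\,y^{(k)}_1\neq0$. The annihilator of $M_k=\overline{Ry_1^{(k)}}$ contains none of $r_1,\dots,r_k$. So the Fourier transform of the invariant probability measure on the coset $y_2^{(k)}+M_k$ vanishes at $r_1,\dots,r_k$, and these measures converge weakly to the Haar measure of $M$. By the moves $y_2\mapsto y_2+ry_1$, they are all supported in the projection of $X$ to the second coordinate. This projection is compact and therefore equals $M$.

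In particular, $X$ contains a point whose second coordinate is free. Applying the moves $y_1\mapsto y_1+ry_2$ and taking limits, we see that every $u\in M$ is the first coordinate of a point of $X$. If $u$ is free, the moves $y_j\mapsto y_j+ry_1$ for $j\geq2$ show that $\{u\}\times M^{m-1}\subseteq X$. Since the free elements are dense, $X=M^m$.
\end{proof}

\end{document}
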